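\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mO}{\mathcal O}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\mY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Acrys}{A_{\mathrm{crys}}}
\newcommand{\Bcrys}{B_{\mathrm{crys}}}
\newcommand{\Bdrp}{B_{\mathrm{dR}}^+}
\newcommand{\Bdr}{B_{\mathrm{dR}}}
\newcommand{\hot}{\widehat\otimes}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
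\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Semistable lattices over nonarchimedean fields]{$\Z_p$-lattices in semistable Galois representations of arbitrary nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any complete nonarchimedean field of mixed characteristic. The valuation need not be discrete, and nothing is assumed about the residue field or the defect. We prove that log prismatic $F$-crystals on $\mO_K$ are equivalent to semistable pairs $(T,\Xi)$, where $T$ is a $\Z_p$-representation of $\Gal_K$ and $\Xi$ is a $\Bdrp$-lattice. We also prove the corresponding theorem for every semistable formal scheme over $\mO_K$.
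\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $0$, complete for a rank one valuation of residue characteristic $p$. Let $C$ be a completed algebraic closure, and give $\mO_K$ the log structure $P=\mO_K\setminus\{0\}$. Suppose for a moment that the valuation is discrete and the residue field is perfect. Extending a theorem of Bhatt--Scholze \cite{BS23}, Du--Liu \cite{DL} and Yao \cite[Theorem 1.1]{Yao} proved that log prismatic $F$-crystals on $\mO_K$ are equivalent to $\Z_p$-lattices in semistable $\Gal_K$-representations. Du--Liu--Moon--Shimizu \cite{DLMS} allowed residue fields with a finite $p$-basis. At the other extreme $K=C$, a theorem of Fargues classifies $F$-crystals by finite free $\Z_p$-modules with a $\Bdrp$-lattice. In this paper we treat every $K$.

A \emph{pair} $(T,\Xi)$ consists of a finite free $\Z_p$-module $T$ with a continuous $\Gal_K$-action and a $\Gal_K$-stable $\Bdrp$-lattice $\Xi\subset T\otimes\Bdr$. Following Faltings \cite{Fal}, we call it \emph{semistable} if there are a log $F$-isocrystal $D$ on $\mO_K/p$ and a $(\varphi,\Gal_K)$-equivariant isomorphism
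\[
D(\Acrys)\otimes\Bcrys\cong T\otimes_{\Z_p}\Bcrys
\]
under which $\Xi=D(\Acrys)\otimes\Bdrp$. No filtration on $D$ and no transversality condition is required.

\begin{theorem}\label{thm:point}
For every $K$, the \'etale realization is an equivalence
\[
\mathrm{Vect}^{\varphi}\big((\mO_K,P)^{\log}_{\Prism},\mO_\Prism\big)\xrightarrow{\ \sim\ }\{\text{semistable pairs }(T,\Xi)\}.
\]
\end{theorem}

The lattice $\Xi$ cannot be omitted in general: if $\mu_{p^\infty}\subset K$, then $\mO_\Prism$ and $\mO_\Prism\{1\}$ have the same $T$. It can be omitted whenever Tate's vanishing theorem holds for $K$.

\begin{corollary}\label{cor:tate}
If $C(1)^{\Gal_K}=0$, then $\mE\mapsto T(\mE)$ is an equivalence from log prismatic $F$-crystals on $\mO_K$ to the full subcategory of $\mathrm{Rep}_{\Z_p}(\Gal_K)$ of lattices associated with a log $F$-isocrystal as above.
\end{corollary}

The hypothesis holds for discretely valued fields by Tate's theorem. It also holds for some non-discrete ones, such as the completion of $\Q_p(x)$ for a Gauss norm of radius outside $p^{\Q}$ (apply Tate's theorem to the coefficients of Laurent series). In the setting of \cite{DL,Yao}, a log $F$-isocrystal is a $(\varphi,N)$-module and association is Fontaine's semistability (see \cite[\S4]{DLMS}), so Corollary \ref{cor:tate} gives back their theorem.

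Theorem \ref{thm:point} is the zero-dimensional case of the following result.

\begin{theorem}\label{thm:family}
For every $K$ and every semistable formal scheme $X$ over $\mO_K$, the \'etale realization is an equivalence from analytic log prismatic $F$-crystals on $X$ to semistable pairs on $X_\eta$.
\end{theorem}

Here the local equations are $x_0\cdots x_r=\pi$ with any nonzero $\pi\in\mO_K$. The case where $K$ is discretely valued with perfect residue field and $\pi$ is a uniformizer is proved in \cite{DLMS}. Over such fields the crystalline analogue is known for smooth $X$ \cite{GR,DLMS0} and for regular $X$ \cite{Guo}.

Let us describe the proof. The isocrystal $D$ provides descent data away from $p=0$ and $I=0$. Once these are known to preserve the lattice $T\otimes\Bdrp$, a Frobenius estimate from \cite{DL,Pham} shows that they are bounded. In the classical case the lattice is preserved because it comes from a filtered $K$-vector space. For general $K$ there is no such description, and no Breuil--Kisin prism. The main step is Theorem \ref{thm:lattice}, which shows that Galois stability alone forces the lattice to descend. We deduce it by iterating a descent along Frobenius, with a total loss independent of the number of steps. The input is a low-degree form of $F$-smoothness \cite{BM}. That property was established for discrete valuation rings in \cite{BM} and for valuation rings over a perfectoid one in \cite{Bouis}, and is conjectured for all valuation rings in \cite{BK}. We prove what we need directly.

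\begin{remark}
With $P$ replaced by $\mO_K^\times$, the same proofs give the crystalline analogues for $\mO_K$ and for smooth formal schemes over it. We do not treat valuations of higher rank or horizontal divisors. Nor do we claim, for general $K$, a description of semistability by $B_{\mathrm{st}}$-admissibility.
\end{remark}

\subsection*{Notations}
Prisms $(Y,I)$ are bounded, and $\bar Y=Y/I$. Flatness is meant in the complete sense. A \emph{transversal} prism is one with $\bar Y$ $p$-torsion free and, in this paper, $I=(d)$ principal. For such $Y$ put $\Bdrp(Y)=Y[1/p]^\wedge_I$, and let $Y\ang{I/p^k}$ be the $p$-completion of $Y[d/p^k]\subset Y[1/p]$. A \emph{point} of $Y$ is a map of prisms $Y\to\Ainf(\mO_{C'})$ with $C'$ complete algebraically closed of characteristic $0$. On $\Ainf$ we use $I=\ker\theta=(\xi)$, where $\xi=\mu/\mu_0$, $\mu=[\epsilon]-1$ and $\mu_0=\varphi^{-1}(\mu)$.

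\section{Log prismatic $F$-crystals}

We use two standard facts throughout.
\begin{itemize}
\item[(A)] For an extension of valuation rings, the cotangent complex has homology only in degrees $0$ and $1$, and $H_1$ is torsion free \cite[Theorem 6.5.8]{GaRa}. So the extension is quasisyntomic, and $H_1=0$ in generic characteristic $0$.
\item[(B)] Let $R\to R'$ be quasisyntomic with $R'$ perfectoid, and let $Z$ be a prism over $R$. The coproduct of $Z$ and $\Ainf(R')$ among prisms over $R$ is $\Prism_{\bar Z\hot_RR'/Z}$. Its reduction modulo $I$ is faithfully flat over $\bar Z\hot_RR'$. See \cite[proof of Proposition 7.11]{BS22} and \cite[\S7]{BL}.
\end{itemize}

\subsection{The absolute log prismatic site}\label{ss:site}
A log formal scheme $X$ over $\mO_K$ is \emph{semistable} if it is \'etale locally \emph{small}. This means that $X=\Spf R$ is \'etale over
\[
\mO_K\ang{x_0,\dots,x_r,x_{r+1}^{\pm1},\dots,x_n^{\pm1}}/(x_0\cdots x_r-\pi),\qquad \pi\in P,
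\]
with the chart $Q$ generated by $P,x_0,\dots,x_r,x_{r+1}^{\pm1},\dots,x_n^{\pm1}$ subject to the same relation. Thus $Q^{\mathrm{gp}}=K^\times\times\Z^n$. The sites and functors below do not depend on the chart. Full faithfulness is local, and once it is known, so is membership in the essential image. We therefore assume that $X$ is small.

\begin{definition}
Let $J$ be an ideal in the Jacobson radical of a ring $Z$, and let $R\to Z/J$ be given. A \emph{lift of $Q$} is an extension of abelian groups
\[
1\to1+J\to L\to Q^{\mathrm{gp}}\to1
\]
with a multiplicative map $\alpha:L^+\to Z$ on the preimage $L^+$ of $Q$, which is the inclusion on $1+J$ and lifts $Q\to Z/J$. A \emph{log prism} over $X$ is a prism $(Y,I)$ over $R$ with a lift $L_Y$ of $Q$ and a map $\delta_{\log}:L_Y\to Y$ such that $\delta_{\log}(1)=0$ and
\begin{gather*}
\delta_{\log}(\ell\ell')=\delta_{\log}(\ell)+\delta_{\log}(\ell')+p\delta_{\log}(\ell)\delta_{\log}(\ell'),\\
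\delta(\alpha(\ell))=\alpha(\ell)^p\delta_{\log}(\ell)\qquad(\ell\in L_Y^+).
\end{gather*}
\end{definition}

This is the strict site of \cite{Kos}, written in a chart as in \cite[Lemma 2.1]{DLMS}. Allowing non-strict log prisms does not change the category of crystals, since each functorially receives a map from a strict one with the same underlying prism. Any prism under a log prism becomes a log prism by pushout.

\begin{example}\label{ex:cover}
Choose $\pi^\flat$. Let $A^\square$ be the \'etale algebra over
\[
\Ainf\ang{x_0,\dots,x_r,x_{r+1}^{\pm1},\dots,x_n^{\pm1}}/(x_0\cdots x_r-[\pi^\flat])
\]
lifting $R\hot_{\mO_K}\mO_C$, with $\delta(x_i)=0$. It is a log prism, with $L$ generated by $1+I$, the $x_i$, and the $[y]$ with $y^\sharp\in K^\times$. Its perfection is $A=\Ainf(\widetilde R)$, where $\widetilde R$ is obtained by adjoining compatible $p$-power roots of the $x_i$ (cf.\ \cite[\S3]{CK}). The exponents of $x_1,\dots,x_n$ give a grading
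\[
A=\widehat{\bigoplus}_{a\in\Theta}A_a,\qquad \Theta=(\Z[1/p]/\Z)^n,\qquad A_0=A^\square.
\]
Let $A[\Theta]^\wedge$ be the completed group ring, with basis $e_a$ and $\delta(e_a)=0$. The inclusion and the coaction $f\mapsto fe_a$ ($f\in A_a$) are two maps of log prisms $A\rightrightarrows A[\Theta]^\wedge$, with equalizer $A^\square$.
\end{example}

Let $V_1,\dots,V_s$ be the $p$-completed local rings of $R$ at the generic points of $R/\fm_KR$. The module $R/p$ is free over $\mO_K/p$, as one sees by descending to an artinian local subring. So every nonzero element of $R$ has the form $cf$ with $c\in P$ and $f\notin\fm_KR$. Since $R/\fm_KR$ is reduced, the $V_i$ are rank one valuation rings. The same argument applies to the finite layers of $\widetilde R$. It follows that
\begin{equation}\label{eq:shilov}
R/p\hookrightarrow\textstyle\prod_iV_i/p,\qquad \widetilde R/p\hookrightarrow\prod_i\widetilde R\otimes_RV_i/p,
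\end{equation}
and that $\widetilde R=\widetilde R[1/p]^\circ$. Moreover $\widetilde R\hot_RV_i$ is a finite product of valuation rings, each a completed algebraic extension of $V_i$.

\begin{example}
A \emph{test ring} is a perfectoid Tate ring $S$ with a map $R\to S^\circ$ that extends to $\widetilde R$. The extension is not part of the data. The prism $A_S=\Ainf(S^\circ)$ is functorially a log prism: $L^+$ consists of the $(z,q)\in A_S\times Q$ such that $z$ lifts $q$ and $z=u[y]$ with $u$ a unit, and $\delta_{\log}(z,q)=\delta(u)/u^p$. Every map $A^\square\to A_S$ of prisms over $R$ induces this structure.
\end{example}

\subsection{A flat cover}

\begin{proposition}\label{prop:cover}
For every log prism $Z$ over $X$, the coproduct of $Z$ and $A^\square$ exists and is faithfully flat over $Z$.
\end{proposition}

\begin{proof}
Say that $\ell\in L$ has \emph{rank one} if $\delta_{\log}(\ell)=0$. Let $m_j\in L_Z$ be a family. For $u_j\in1+I$, the element $m_ju_j$ has rank one exactly when $\delta(u_j)=u_j^p\delta_{\log}(m_j^{-1})$. Give $Z[u_j]$ this $\delta$-structure. Its prismatic envelope along the $u_j-1$ is the universal prism over $Z$ with rank one lifts of the images of the $m_j$ in $Q^{\mathrm{gp}}$. It is faithfully flat over $Z$, by \cite[Proposition 3.13, Example 7.9]{BS22} and passage to filtered colimits. By \'etaleness, a map $A^\square\to Y$ amounts to rank one lifts of $x_1,\dots,x_n$ and a map $\Ainf\to Y$ of log prisms over $\mO_K$. So we may assume $X=\Spf\mO_K$.

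Put $H=\{y\in C^{\flat\times}:y^\sharp\in K^\times\}$. A superscript $+$ denotes the elements of valuation $v\ge0$. A map of log prisms $\Ainf\to Y$ is a map $f$ of prisms over $\mO_K$ together with a homomorphism $s:H\to L_Y$ over $K^\times$ such that
\begin{equation}\label{eq:s}
\delta_{\log}\circ s=0,\qquad \alpha(s(y))=f([y])\quad(v(y)\ge0).
\end{equation}
Choose $y_j\in H$ whose valuations form a basis of $v(K^\times)/p$. Let $H'$ be generated by $H$ and the $y_j^{1/p^m}$, and let $K'$ be the completion of $K(H'^\sharp)$. Then $v$ identifies $H'/H$ with $v(K^\times)[1/p]/v(K^\times)$. Hence coset representatives give an orthogonal basis of $K'$, and $\mO_{K'}=\mO_K\hot_{\Z[H^+]}\Z[H'^+]$. For a prism $Y$ over $Z$, consider the following successive data.
\begin{enumerate}
\item Rank one lifts $\ell_j\in L_Y$ of the $y_j^\sharp$. Let $L'_Y$ be obtained by formally adjoining rank one elements $\ell_j^{1/p^m}$.
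\item A multiplicative extension of $\alpha$ to $L_Y'^+$ compatible with $\delta_{\log}$. This makes $\bar Y$ an $\mO_{K'}$-algebra.
\item A map $f:\Ainf\to Y$ of prisms over $\mO_{K'}$.
\end{enumerate}
Each step is represented by a faithfully flat extension. For (1) this was shown above, and for (3) it follows from (A) and (B). For (2), take the completed base change along $\Z[L^+]\to\Z[L'^+]$, with the $\delta$-structure prescribed by $\delta_{\log}$. The module $\Z[L'^+]$ is a direct sum over $L'/L$ of filtered unions of free modules of rank one, and one summand is $\Z[L^+]$.

A pair $(f,s)$ gives such data: put $\ell_j=s(y_j)$, extend $s$ to $H'\to L'_Y$, and extend $\alpha$ by \eqref{eq:s}. Conversely, suppose (1)--(3) are given. For $w\in H$ with $v(w)=0$, the second equation of \eqref{eq:s} determines $s(w)$, and $s(w)$ has rank one. For $y\in H'$, write $y=z_m^{p^m}w_m$ with $z_m\in H'$ and $v(w_m)=0$. Choose $\tilde z_m\in L'_Y$ over $z_m^\sharp$. Up to $(1+I)^{p^m}\subset1+I(p,I)^m$, the element $\tilde z_m^{p^m}s(w_m)$ is independent of the choices. So
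\[
s(y)=\lim_m\tilde z_m^{p^m}s(w_m)
\]
exists, is multiplicative in $y$, and sends $y_j^{1/p^m}$ to $\ell_j^{1/p^m}$. We have $\delta_{\log}(\tilde z_m^{p^m})\in p^mY$, and $\alpha(\tilde z_m)\equiv f([z_m])$ modulo $I$ if $v(y)\ge0$. Thus \eqref{eq:s} holds in the limit. Any homomorphism satisfying \eqref{eq:s} is given by this formula, so the two constructions are inverse.
\end{proof}

\subsection{$F$-crystals}
An \emph{analytic $\varphi$-module} over a prism $Y$ is a vector bundle $M$ on $U(Y)=\Spec Y\setminus V(p,I)$ with an isomorphism $\varphi^*M[1/I]\cong M[1/I]$. An \emph{analytic log prismatic $F$-crystal} is a system of these on all log prisms, compatible with base change. Using $\Spec Y$ instead of $U(Y)$ gives \emph{log prismatic $F$-crystals}.

Both kinds of bundles satisfy flat descent \cite[Remark 3.2]{GR}. By Proposition \ref{prop:cover}, both kinds of crystals are therefore descent data on the \v Cech nerve of $A^\square$. For transversal $Y$ we have $\Gamma(U(Y),\mO)=Y$. Bundles on $U(\Ainf)$ are free \cite[Lemma 4.6]{BMS1}, so the two notions agree for $X=\Spf\mO_K$.

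Let $M$ be an analytic $\varphi$-module over a transversal $Y$. Choose global generators $\lambda_1,\dots,\lambda_k$ of $M^\vee$. They embed $M$ as a subbundle of $\mO^k$, and we call the values of the $\lambda_i$ \emph{coordinates}. Embedding the quotient bundle in the same way shows that $M$ is the kernel of a matrix over $Y$. Hence, if $Y\subset Y'$ and $p$ or $d$ is invertible in $Y'$, an element of $M\otimes Y'$ lies in $\Gamma(M)$ exactly when its coordinates lie in $Y$. The $\varphi^*\lambda_i$ generate $M^\vee[1/d]$. So there are $h\ge0$ and a matrix $c$ over $Y$ such that the coordinate vector $b$ of any $\varphi$-invariant element satisfies
\begin{equation}\label{eq:frob}
d^hb=c\,\varphi(b).
\end{equation}

\begin{lemma}\label{lem:points}
If $m\in\Gamma(M)$ is $\varphi$-invariant and divisible by $p$ at every point of $Y$, then $m\in p\Gamma(M)$. In particular, if $m$ vanishes at every point, then $m=0$.
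\end{lemma}

\begin{proof}
By \eqref{eq:frob}, the coordinates of $m$ generate an idempotent ideal of the Banach $\mathbb F_p(\!(d)\!)$-algebra $(Y/p)[1/d]$. Being finitely generated, this ideal is generated by an idempotent. If the idempotent is nonzero, it has value $1$ under some bounded multiplicative seminorm. This gives a map $Y/p\to\mO_F$, with $F$ complete algebraically closed, which sends $d$ to a pseudo-uniformizer. Its $\delta$-lift $Y\to W(\mO_F)$ is a point contradicting the hypothesis. As $Y/p$ is $d$-torsion free, the coordinates lie in $pY$.
\end{proof}

\subsection{Semistable pairs}
A \emph{thickening} is a $p$-complete $p$-torsion free ring $Z$ with a PD ideal $J\ni p$, a map $R\to Z/J$ and a lift of $Q$. Its Frobenius twist $Z^F$ is obtained by composing $R\to Z/J$ with Frobenius and pulling back $L$ along the $p$-th power map of $Q^{\mathrm{gp}}$. A \emph{log $F$-isocrystal} is a system of finite projective $Z[1/p]$-modules $D(Z)$, compatible with base change, with natural isomorphisms $D(Z^F)\cong D(Z)$.

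For a transversal log prism $Y$, the ring $Y\ang{I/p}$ with $J=(p)$ is a thickening. So is $\Acrys(S^\circ)$ for a test ring $S$, and it maps to $A_S\ang{I/p}$. In both cases $\varphi$ and $\ell\mapsto\ell^p(1+p\delta_{\log}(\ell))$ define a map $Z\to Z^F$, so $D(Z)$ is a $\varphi$-module.

\begin{definition}
A \emph{pair} on $X_\eta$ is a $\Z_p$-local system $T$ with a $\mathbb B^+_{\mathrm{dR}}$-lattice $\Xi\subset T\otimes\mathbb B_{\mathrm{dR}}$ on the $v$-site. It is \emph{semistable} if there are a log $F$-isocrystal $D$ and $\varphi$-equivariant isomorphisms
\begin{equation}\label{eq:assoc}
D(\Acrys(S^\circ))[1/\mu]\cong T\otimes\Acrys(S^\circ)[1/p\mu],
\end{equation}
natural in the test rings $S$ on which $T$ is constant, such that $D(\Acrys(S^\circ))$ spans $\Xi(S)$.
\end{definition}

For $X=\Spf\mO_K$ this is the definition in the introduction. Indeed, an equivariant isomorphism over $C$ can be pulled back along any $K$-map $C\to S$, and independence of that map can be tested at geometric points.

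\section{The \'etale realization}

\subsection{Construction and admissibility}
Recall Fargues's theorem (\cite[Theorem 14.1.1]{SW}, \cite[Lemma 4.26]{BMS1}). For a finite free $\varphi$-module $M$ over $\Ainf$, put $T=(M\otimes W(C^\flat))^{\varphi=1}$. Then $M[1/\mu_0]=T\otimes\Ainf[1/\mu_0]$, and $M\mapsto(T,\varphi^*M\otimes\Bdrp)$ is an equivalence onto pairs over $C$.

Now let $M$ be an analytic $\varphi$-module over $A_S$, and let $T$ be the local system attached to $M\otimes W(S^\flat)$. Power-boundedness in $S^\flat$ can be tested at points. Taking coordinates, we get:
\begin{equation}\label{eq:pointwise}
\text{an element of $M\otimes W(S^\flat)$ lies in $\Gamma(M)$ if it does so at every point.}
\end{equation}
Suppose $T$ is constant and $\xi^hM\subset\varphi^*M\subset\xi^{-h}M$. The pair $(\Z_p,\xi^h\Bdrp)$ corresponds to $\mu_0^h\Ainf$. So Fargues's theorem and \eqref{eq:pointwise} give $\mu_0^hT\subset\Gamma(M)$, and likewise for the duals. Hence
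\begin{equation}\label{eq:mu}
M[1/\mu_0]=T\otimes\mO[1/\mu_0].
\end{equation}
In particular $M\otimes\Bdrp(A_S)=T\otimes\Bdrp(A_S)$, and $\Xi=\varphi^*M\otimes\Bdrp(A_S)$ is a lattice. Applying this to $M=\mE(A_S)$ defines the \emph{\'etale realization} $(T(\mE),\Xi(\mE))$ of an analytic log prismatic $F$-crystal $\mE$. It respects tensor products and duals.

\begin{proposition}\label{prop:adm}
The pair $(T(\mE),\Xi(\mE))$ is semistable.
\end{proposition}

\begin{proof}
Let $(Z,J,L)$ be a thickening. The Witt vector Frobenius induces a ring map $Z\to W(Z)/p$, $z\mapsto[z^p]$. It kills $J$: for $z\in J$, the series $\exp(zX)\in Z[\![X]\!]$ provides a Witt vector with ghost components $(z,0,0,\dots)$. So $(W(Z),(p))$ is a prism over $R$. Push out $L$ along $1+J\to1+pW(Z)$, $u\mapsto[u]^p$. Sending $\ell\in L^+$ to $[\alpha(\ell)]^p$, with $\delta_{\log}(\ell)=0$, makes $W(Z)$ a log prism. Define
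\[
D(Z)=\mE(W(Z))\otimes_{W(Z)[1/p]}Z[1/p].
\]
Frobenius is a map of log prisms $W(Z)\to W(Z^F)$, so $\varphi_\mE$ makes $D$ a log $F$-isocrystal.

For $Z=\Acrys(S^\circ)$, the $\delta$-map $A_S\to W(Z)$ lifting $\varphi:A_S\to Z$ sends $[y]$ to $[[y]]^p$. It is a map of log prisms, natural in $S$. Hence $D(Z)=\varphi^*\mE(A_S)\otimes Z[1/p]$, compatibly with $\varphi$. The Frobenius pullback of \eqref{eq:mu} now gives \eqref{eq:assoc}, with the required lattice.
\end{proof}

\subsection{Full faithfulness}

\begin{proposition}\label{prop:ff}
The \'etale realization is fully faithful.
\end{proposition}

\begin{proof}
Faithfulness follows from Lemma \ref{lem:points}. By taking internal Homs, it remains to show that a section $m$ of $T(\mE)$ lying in $\Xi(\mE)$ comes from a $\varphi$-invariant section of $\mE$. Fargues's theorem and \eqref{eq:pointwise} give $m\in\Gamma(\mE(A))$. Its two pullbacks to $A[\Theta]^\wedge$ agree at all points, so they agree by Lemma \ref{lem:points}. Using coordinates defined over $A^\square$, we get $m\in\Gamma(\mE(A^\square))$. Every point of $A^\square$ factors through $A$. The same lemma therefore shows that the two pullbacks of $m$ to the self-coproduct of $A^\square$ agree.
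\end{proof}

\section{Descent of $\Bdrp$-lattices}\label{sec:lattice}

There are no log structures in this section. Let $\mS^\bullet$ be the $p$-completed \v Cech nerve of $\mO_K\to\mO_C$, and put $B^\bullet=\Prism_{\mS^\bullet}$. By (A) and (B), $B^m$ is the coproduct of $m+1$ copies of $\Ainf$ over $\mO_K$, and is flat over each. A \emph{crystal} is a cartesian cosimplicial module $\mF$. We write $\partial$ for its differential and $H^i(\mF)$ for its cohomology. Each $g\in\Gal_K$ defines a map $B^1\to B^0$, so $\Gal_K$ acts on $\mF^0$. Put $\bar\mO\{j\}=I^j/I^{j+1}$.

Let $\mN^k=\varphi^{-1}(I^k)\subset B^\bullet$ be the Nygaard filtration. By \cite[Theorem 12.2]{BS22}, $\varphi$ identifies $\mN^k/\mN^{k+1}$ termwise with the $k$-th step of the conjugate filtration of $\bar\mO\{k\}$. In particular $B^\bullet/\mN^1=\mS^\bullet$, and
\begin{equation}\label{eq:nygaard}
\varphi:\mN^k/\mN^{k+1}\hookrightarrow\bar\mO\{k\}\quad\text{has $p$-torsion free cokernel.}
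\end{equation}

\subsection{Cartier theory in low degrees}
Fix $\varpi\in\fm_K$ with $\varpi^p\mid p$, assuming that one exists, and choose $t\in\mO_C^\flat$ with $t^\sharp=\varpi$. Let $\fa$ be the kernel of the surjective Frobenius $\mS^1/\varpi\to\mS^1/\varpi^p$. Since Frobenius $\mO_C/\varpi\to\mO_C/\varpi^p$ is injective, the multiplication map $\mS^1/\varpi\to\mO_C/\varpi$ kills $\fa$.

\begin{lemma}\label{lem:C0}
If $a\in\mO_C/\varpi$ and $\partial a\in\fa^2$, then $\partial a=0$.
\end{lemma}

\begin{proof}
Adding $1$ if necessary, assume that $a$ is a unit. Since $\partial a\in\fa$, flat descent gives $a^p\in\mO_K/\varpi^p$. So we may lift $a$ to a $p$-th root of some $x\in\mO_K^\times$. Suppose $\partial a\ne0$. Then the disc $|z-a|\le|\varpi|$ contains no element of $K$. It contains all conjugates of $a$, so it is Galois stable. Averaging conjugates shows that it contains no element of degree less than $p$ over $K$. In particular $K_1=K(a)$ has degree $p$.

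We first claim that
\begin{equation}\label{eq:da}
p\varpi^{-p}\,da\ne0\quad\text{in }\Omega:=\Omega_{\mO_{\overline K}/\mO_K}.
\end{equation}
For $f\in K[X]$ of degree less than $p$, put $\nabla(f(a))=f'(a)$. Let $f,g$ be two such nonzero polynomials with $f(a),g(a)\in\mO_{K_1}$, and write $fg=h+(X^p-x)q$ with $\deg h<p$. The Leibniz rule for $\nabla$ fails by $pa^{p-1}q(a)$. Choose $\rho>|\varpi|$ smaller than the distance from $a$ to every root of $fg$. For the Gauss norm of center $a$ and radius $\rho$ we have $|fg|_\rho=|f(a)g(a)|\le1$. All roots of $X^p-x$ lie in this disc, so Weierstrass division gives
\[
|q(a)|\le|q|_\rho\le\rho^{-p}<|\varpi|^{-p}.
\]
Thus $\nabla:\mO_{K_1}\to K_1/p\varpi^{-p}\fm_{K_1}$ is a derivation with $\nabla a=1$. Hence $p\varpi^{-p}da\neq0$ in $\Omega_{\mO_{K_1}/\mO_K}$. This module injects into $\Omega$ by (A), which proves \eqref{eq:da}.

Let $J$ be the kernel of multiplication on the $p$-torsion free ring $\mO_{\overline K}\otimes_{\mO_K}\mO_{\overline K}$, so that $J/J^2=\Omega$. For $f\in J$ with $\varpi^p\mid f^p$, let $\psi(f)$ be the class of $f^p/\varpi^p$ in $J/J^2$. Since $\varpi^p\mid p$, the map $\psi$ is additive. It kills $\varpi J$ and products of two such elements. So it defines a map $\fa/\fa^2\to\Omega$. The two copies $a_1,a_2$ of $a$ satisfy $a_1^p=a_2^p$, and
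\[
\frac{(X-Y)^p-X^p+Y^p}{p}\equiv-Y^{p-1}(X-Y)\pmod{(X-Y)^2}.
\]
Therefore $\psi(a_1-a_2)=-p\varpi^{-p}a^{p-1}da\ne0$. This contradicts $\partial a\in\fa^2$.
\end{proof}

\begin{lemma}\label{lem:C1}
A $1$-cocycle of $\bar\mO\{j\}/\varpi$ which lies in $\mN^2\cdot(\bar\mO\{j\}/\varpi)$ is zero.
\end{lemma}

\begin{proof}
Put $\bar\mS^m=\mS^m/\varpi^p$, so that $\Prism_{\bar\mS^m}=\Acrys(\bar\mS^m)$. The $m+1$ images of $t$ in $\Acrys(\bar\mS^m)/p$ differ by elements of the PD ideal, so they have the same $p$-th power. Let $\mP^m$ be the quotient of $\Acrys(\bar\mS^m)/p$ by the divided powers $\gamma_k(t^p)$, $k\ge1$. This is a cosimplicial PD ring. It is the PD envelope of $(\bar\mS^m)^\flat/t^p\to\bar\mS^m$, and equals the derived de Rham cohomology of $\bar\mS^m$ over any of the copies of $\bar\mS^0$. By the K\"unneth formula,
\[
\mP^m=\Acrys(\bar\mS^m)\otimes_{\Acrys(\bar\mS^0)}\bar\mS^0=B^m\otimes_{\Ainf,\theta\varphi}\bar\mS^0=B^m/(p,[t])=\bar B^m/\varpi .
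\]
This identification is induced by $B^\bullet\to\Prism_{\bar\mS^\bullet}$, so it is cosimplicial. The generator $p$ of $I\Prism_{\bar\mS^\bullet}$ trivializes the twist.

We use the description of derived de Rham cohomology in \cite[Proposition 8.12, Theorem 8.14]{BMS2}. The ideal $\mN^2$ maps into the step $\Fil^2$ of the PD filtration. The module $N^m=\Fil^1/\Fil^2=L_{\bar\mS^m/\bar\mS^0}[-1]$ is flat over $\bar\mS^m$. The PD filtration and the exhaustive conjugate filtration satisfy, cosimplicially,
\[
\Fil^i/\Fil^{i+1}=\Gamma^i(N^\bullet),\qquad\Fil_i/\Fil_{i-1}=\Gamma^i(N^\bullet/\varpi).
\]
For $i=1$ the second identification sends $f$ to a unit times $\gamma_p(f)$. Finally $\Fil_0=\mS^\bullet/\varpi$, and $\mP^1/\Fil^2=\Fil_0/\fa^2$.

Let $p_{01},p_{02},p_{12}$ be the three maps from degree $1$ to degree $2$. By the K\"unneth formula, $N^2$ is the direct sum of any two of the $p_{ab}^*N^1$. So the inclusion $p_{02}^*N^1\to p_{01}^*N^1\oplus p_{12}^*N^1$ is isomorphic to a diagonal map. This has two consequences, both for $N$ and for $N/\varpi$.
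\begin{enumerate}
\item A $1$-cocycle $z$ in $\Gamma^i$ vanishes if $i\ge2$. Indeed $p_{02}^*z$ is primitive, the comultiplication $\Gamma^i\to\Gamma^{i-1}\otimes\Gamma^1$ is injective on flat modules, and $p_{02}$ is faithfully flat.
\item A $1$-cocycle $z$ in $\Gamma^1$ vanishes if it does so after tensoring along $\mS^1\to\mO_C$. Indeed $p_{02}^*z$ and $p_{01}^*z$ correspond under an isomorphism of modules. Now tensor along the map $\mS^2\to\mS^1$ identifying the factors $0$ and $1$.
\end{enumerate}
Let $c\in\Fil^2\mP^1$ be a cocycle. By (1), it lies in every $\Fil^i$ and in $\Fil_1$.

Let $F^*N^1$ be the Frobenius pullback of $N^1$. The ring $\mP^1/\Fil^2\oplus F^*N^1$ is a square-zero extension of $\bar\mS^1$ by $N^1\oplus F^*N^1$. Give this ideal the PD structure with $\gamma_p(f,g)=(0,f\otimes1)$ \cite[Tag 07GS]{Stacks}. The map from $(\bar\mS^1)^\flat/t^p$ to the first summand extends to a PD map from $\mP^1$. Its second component kills $\Fil^{p+1}$ and $\Fil_0$. On $\Fil_1/\Fil_0=N^1/\varpi$ it is, up to a unit, reduction modulo $\fa$. So the class of $c$ lies in $\fa\cdot(N^1/\varpi)$, and vanishes by (2).

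Thus $c$ is a cocycle of $\mS^\bullet/\varpi$. By flat descent $c=\partial a$ with $a\in\mO_C/\varpi$. Since $c\in\Fil_0\cap\Fil^2=\fa^2$, Lemma \ref{lem:C0} gives $c=0$.
\end{proof}

\subsection{Descent along Frobenius}
Let $\mathscr C$ be the class of finite iterated extensions of the crystals $\bar\mO\{j\}/p$, $j\in\Z$. Modulo $p$ we have $\varphi^*I=I^p$. So $\mathscr C$ is stable under $\varphi^*$ and under tensoring with $\varphi^{k*}I$.

\begin{lemma}\label{lem:frobdesc}
For $\mF\in\mathscr C$, the map $\varphi:\mN^1\otimes\mF\to I\otimes\varphi^*\mF$ is bijective on $H^0$ and injective on $H^1$.
\end{lemma}

\begin{proof}
Consider crystals that are termwise $B^m/(p,[t])$ for a pseudo-uniformizer $t$. The sequences $(p,[t])$ and $(p,[t]^p)$ are regular on $B^m$, and $B^m/\mN^1$ is $p$-torsion free. So on such crystals both sides agree with their derived versions. The assertion is therefore stable under extensions.

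Suppose first that $K$ is discretely valued. Then $\mO_K$ is regular, hence $F$-smooth \cite[Definition 1.7 and \S4]{BM}. This gives two statements about totalizations. The Nygaard filtration on each $B^\bullet\{j\}$ is complete, and the fiber of \eqref{eq:nygaard} modulo $p$ lies in degrees $\ge k+2$. Twisting does not change these graded maps, because line bundles on $\mO_K$ are trivial. Since $I^j/p\cong B^\bullet\{j(1-p)\}/p$, the fiber of our map for $\mF=I^j/p$ lies in degrees $\ge3$. Hence for $\mF=\bar\mO\{j\}/p$ it lies in degrees $\ge2$, as required.

Otherwise $p$ is a product of elements $\varpi\in\fm_K$ with $\varpi^p\mid p$, and we may take $\mF=\bar\mO\{j\}/\varpi$. Our map is bijective in cosimplicial degree $0$. So it suffices to show that a $1$-cocycle $c$ in its kernel vanishes. Note that $(p,[t])=(\varphi^{-1}(\xi),[t])$. After trivializing the twist over $B^1$, the map in degree $1$ is
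\[
\mN^1/(\varphi^{-1}(\xi),[t])\mN^1\longrightarrow(I/I^2)/\varpi^p.
\]
By \eqref{eq:nygaard} for $k=1$, its kernel is the image of $\mN^2$. Lemma \ref{lem:C1} shows that $c$ maps to zero in $\mF^1$. So $c$ is represented by $\varphi^{-1}(\xi)b+[t]b'$ with $b,b'\in B^1$. Here $b'\in\mN^1$, since $\mS^1$ is torsion free. Now $\varphi(c)=0$ and \eqref{eq:nygaard} for $k=0$ give $b\in[t]B^1+\mN^1$. Hence $c=0$.
\end{proof}

Say that a crystal over $\bar B^\bullet[1/p]$ is \emph{of Tate type} if it is a finite iterated extension of the $\bar\mO\{j\}[1/p]$. This class is stable under duals and twists. It is stable under subcrystals, as one sees by intersecting with the filtration.

\begin{proposition}\label{prop:inv}
If $E$ is of Tate type, then $H^0(E)=(E^0)^{\Gal_K}$.
\end{proposition}

\begin{proof}
In a basis adapted to the filtration, the descent matrix is triangular with diagonal entries in $(\bar B^1)^\times$. Rescaling the basis by powers of $p$ gives a lattice $E^+\subset E$ which is an iterated extension of the $\bar\mO\{j\}$.

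Let $e\in E^{+,0}$ be invariant. At a point of $B^1$, the two embeddings of $C$ differ by an element of $\Gal_K$, so $\partial e$ vanishes there. The ring $(B^1_{\mathrm{perf}}/I)[1/p]$ is perfectoid, hence uniform. After multiplying $e$ by a power of $p$, we may thus assume that $\partial e$ vanishes in $E^{+,1}\otimes B^1_{\mathrm{perf}}$. Fix $m$ and put $\mF=E^+/p^m\in\mathscr C$. Then $\mF^1\otimes B^1_{\mathrm{perf}}=\varinjlim_k\varphi^{k*}\mF^1$. So $\varphi^k(e)\in H^0(\varphi^{k*}\mF)$ for some $k\ge1$.

Put $I_k=I\cdot\varphi(I)\cdots\varphi^{k-1}(I)$. We have
\[
I_k\otimes\varphi^{k*}\mF=I\otimes\varphi^*(I_{k-1}\otimes\varphi^{(k-1)*}\mF).
\]
By Lemma \ref{lem:frobdesc} and induction, the image of $H^0(I_k\otimes\varphi^{k*}\mF)$ in $H^0(\varphi^{k*}\mF)$ lies in $\varphi^kH^0(\mF)$.

Now $\varphi^k(\xi)\equiv p$ modulo $\varphi^{k-1}(\mu)\in I_k$, so $p\in I_k+\varphi^k(I)$. As $B^\bullet/\varphi^k(I)$ is $p$-torsion free, $I_k\otimes B^\bullet/\varphi^k(I)$ injects into it, and $p$ is a global section of this subcrystal. Since $\varphi^k(I)$ kills $\varphi^{k*}\mF$, the element $p\varphi^k(e)$ lies in the image above. Frobenius is bijective on $B^0$, so $pe\in H^0(\mF)$. Thus $p\,\partial e\equiv0$ modulo $p^m$ for every $m$, and $\partial e=0$.
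\end{proof}

\subsection{Galois stable lattices}

\begin{theorem}\label{thm:lattice}
Let $\mD$ be a finite free crystal over $\Bdrp(B^\bullet)$ with $\mD/I$ of Tate type. Then every $\Gal_K$-stable lattice $\Lambda\subset\mD^0[1/\xi]$ is preserved by the descent datum.
\end{theorem}

\begin{proof}
Call a lattice \emph{good} if it is preserved by the descent datum and its reduction modulo $I$ is of Tate type. Each $\xi^{-k}\mD^0$ is good. Choose a good $\Lambda'\supset\Lambda$ with $\Lambda'/\Lambda$ of minimal length, and suppose $\Lambda'\neq\Lambda$.

The nonzero representation $\Lambda'/(\Lambda+\xi\Lambda')$ is an iterated extension of Tate twists $C(j)$. So there is an equivariant surjection $f:\Lambda'/\xi\to C(j)$ killing $\Lambda$. By Proposition \ref{prop:inv} applied to $(\Lambda'/\xi)^\vee\{j\}$, it is a map of crystals. Both maps $\Bdrp\to\Bdrp(B^1)$ are flat, so the kernel $\Lambda''\subset\Lambda'$ is preserved by the descent datum. The crystal $\Lambda''/\xi$ is an extension of $\ker f$ by $\bar\mO\{j+1\}[1/p]$. Hence $\Lambda''$ is good, contradicting minimality.
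\end{proof}

\section{Proof of the equivalence}

\subsection{Boundedness}
The following estimate goes back to \cite{DL}, and to \cite{Pham} for general transversal prisms. We include a proof of the form we need. Frobenius extends to $Y\ang{I/p}[1/d]$, since $\varphi(d)/p=\delta(d)+d^p/p$ is a unit.

\begin{lemma}\label{lem:bounded}
Let $Y$ be transversal. Then $Y\ang{I/p}\to\Bdrp(Y)$ is injective. If a vector $b$ with entries in $Y\ang{I/p}[1/d]\cap\Bdrp(Y)$ satisfies \eqref{eq:frob}, then its entries lie in $Y[1/p]$.
\end{lemma}

\begin{proof}
Choose a $\Z_p$-linear section $\sigma$ of $Y\to\bar Y$. Every element of $\Bdrp(Y)$ is uniquely $\sum\sigma(a_i)d^i$ with $a_i\in\bar Y[1/p]$. It lies in $Y$ exactly when all $a_i\in\bar Y$. It lies in $Y[d/p]$ exactly when $p^ia_i\in\bar Y$ and the $a_i$ have bounded denominators. Completing, we identify $Y\ang{I/p}$ with the series such that $p^ia_i\in\bar Y$ and $p^ia_i\to0$. This proves injectivity, and shows that $b$ has entries in $Y\ang{I/p}[1/p]$.

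Put $F_m=Y+d^mY\ang{I/p}$. The expansions show that $p^mY\ang{I/p}\subset F_m$ and $\bigcap F_m=Y$. For $m\geq h$ they also show that $d^{-h}F_m\cap\Bdrp(Y)\subset F_{m-h}$. The element $\varphi(d^{m+j}/p^j)$ is a $Y$-linear combination of terms $d^{pk}p^{m-k}$. Such a term lies in $Y$ if $k\le m$, and in $d^{pm}Y[d/p]$ otherwise. As $F_{pm}$ is closed, $\varphi(F_m)\subset F_{pm}$.

After multiplying by a power of $p$, assume that $b$ has entries in $F_m$ with $m>h$. By \eqref{eq:frob} they lie in $F_{pm-h}$, and $pm-h>m$. Iterating, they lie in $Y$.
\end{proof}

\subsection{Models}
Fix a semistable pair $(T,\Xi)$ on $X_\eta$, together with $D$ and \eqref{eq:assoc}. Write $D_Y=D(Y\ang{I/p})$ for a transversal log prism $Y$.

We first check that, over $V=V_i$, the completion of $D_Y$ along $I$ does not depend on the log structure. Let $Y$ be any transversal prism over $V$, and put $Z=Y\ang{I/p^3}$. Suppose $x\in V$ divides $p^2$, and let $\tilde x\in Y$ be a lift. Then $\tilde x$ divides an element of $p^2+dY\subset p^2(1+pZ)$. Hence $\tilde x$ divides $p^2$ in $Z$, and any two lifts differ by a factor in $1+pZ$. It follows that
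\[
\tau(p^kx)=p^k\tilde x\qquad(k\in\Z,\ |p|<|x|\le1)
\]
defines a homomorphism $\tau:V[1/p]^\times\to Z[1/p]^\times/(1+pZ)$. The group $\{(z,q):z\in\tau(q)\}$ is a lift of $Q$ which makes $(Z,(p))$ a thickening, functorially in $Y$. Put
\[
\mD_i(Y)=D(Z)\otimes\Bdrp(Y).
\]
At most one of $x_0,\dots,x_r$ is a nonunit in $V$. So $Q^{\mathrm{gp}}$ is generated by elements of $Q$ that divide $p$ in $V$. Consequently every log prism structure on $Y$ induces the lift just defined, and for any such structure $\mD_i(Y)=D_Y\otimes\Bdrp(Y)$.

Regard $(V,(p))$ and $(\bar Y,(p))$ as thickenings with their tautological lifts of $Q$. The maps $Z\to\bar Y\leftarrow V$ give
\begin{equation}\label{eq:trivial}
\mD_i(Y)/I=D(V)\otimes_{V[1/p]}\bar Y[1/p].
\end{equation}
Let $C_i$ be a completed algebraic closure of $V_i[1/p]$. By \eqref{eq:assoc}, $\Lambda_i=T\otimes\Bdrp(A_{C_i})$ is a Galois stable lattice in $\mD_i(A_{C_i})[1/\xi]$. By \eqref{eq:trivial}, Theorem \ref{thm:lattice} applies over the field $V_i[1/p]$. We conclude:
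\begin{equation}\label{eq:indep}
\text{all maps $A_{C_i}\to Y$ of prisms over $V_i$ give the same pullback of $\Lambda_i$.}
\end{equation}

\begin{definition}
Let $Y$ be a transversal log prism receiving some map from $A^\square$. A \emph{model} over $Y$ is an analytic $\varphi$-module $M$ with a $\varphi$-equivariant identification $M\otimes Y\ang{I/p}[1/d]=D_Y[1/d]$ such that:
\begin{itemize}
\item[(a)] at every point of $Y$, it identifies $T(M)$ with $T$, via \eqref{eq:mu} and \eqref{eq:assoc};
\item[(b)] for every transversal prism $Y'$ with maps $Y\to Y'\leftarrow A_{C_i}$ over $R$, the lattice $M\otimes\Bdrp(Y')\subset\mD_i(Y')[1/d]$ is the pullback of $\Lambda_i$.
\end{itemize}
\end{definition}

Pullbacks of models are models. Condition (b) can be checked on a flat cover of $Y'$.

\begin{proposition}\label{prop:unique}
If $\bar Y$ is flat over $R$ or over $\widetilde R$, then any two models over $Y$ are uniquely isomorphic.
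\end{proposition}

\begin{proof}
Let $M,M'$ be models. The identity of $D_Y[1/d]$ is a $\varphi$-invariant element $\beta$ of $(M^\vee\otimes M')\otimes Y\ang{I/p}[1/d]$. By symmetry, it suffices to show that its coordinates $b$ lie in $Y$.

Let $Y_i$ be the coproduct of $Y$ and $A_{C_i}$ among prisms over $R$. By (B) and \eqref{eq:shilov}, the $Y_i$ are transversal and $\bar Y[1/p]\to\prod\bar Y_i[1/p]$ is injective. By (b), $b$ has no pole along $d$ over any $Y_i$. Looking at leading terms, we see that $b$ has entries in $\Bdrp(Y)$. By Lemma \ref{lem:bounded} they lie in $Y[1/p]$.

By (a), $\beta$ is a $\Z_p$-linear map $T(M)\to T(M')$ at every point. So its coordinates there lie in $\Ainf(\mO_{C'})[1/p]\cap W(C'^\flat)=\Ainf(\mO_{C'})$. If $p^kb$ has entries in $Y$ with $k\geq1$, Lemma \ref{lem:points} now shows that $p^{k-1}b$ does too.
\end{proof}

\begin{proposition}\label{prop:modelA}
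There is a model $M$ over $A$, with an isomorphism $T(M)\cong T|_{\widetilde R[1/p]}$ inducing the identifications in \textup{(a)}.
\end{proposition}

\begin{proof}
We use the gluing construction of \cite{GR}. Let $\mY=\Spa A\setminus V(p,[p^\flat])$, with radius function $\log|[p^\flat]|/\log|p|$. Frobenius multiplies the radius by $p$. The ring of functions on $\mY_{[1,\infty]}$ is $A\ang{I/p}[1/p]$. The zeros of $\mu$ on $\mY_{[1,\infty)}$ are the divisors $\varphi^{-k}(\xi)=0$, $k\geq0$, of radius $p^k$.

By Frobenius pullback, $D_A$ spreads out to a $\varphi$-equivariant bundle $\mathcal G$ on $\mY_{(0,\infty]}$. Vector bundles on open subsets of $\mY_{[0,\infty)}$ satisfy $v$-descent \cite[Proposition 19.5.3]{SW}. So $T\otimes\mO$ is a bundle on $\mY_{[0,\infty)}$, and \eqref{eq:assoc} gives a $\varphi$-equivariant isomorphism $\mathcal G\cong T\otimes\mO$ on $\mY_{(0,\infty)}$ away from the divisors $\varphi^k(\xi)=0$, $k\in\Z$, meromorphic along them. Glue $T\otimes\mO$ on $\mY_{[0,p)}$ to $\mathcal G$ on $\mY_{(1,\infty]}$ along $\mY_{(1,p)}$, and call the result $M$. Then $\varphi^*M$ is glued from the same bundles along $\mY_{(1/p,1)}$. So it differs from $M$ by a modification along $\xi=0$.Vector bundles on $\mY$ and on $U(A)$ are equivalent \cite[Theorem 3.8]{Ked}. Thus $M$ is an analytic $\varphi$-module. The identification with $D_A[1/\xi]$, the isomorphism $T(M)\cong T$ and condition (a) hold by construction.

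For (b), note that $\bar Y'$ is an algebra over $\widetilde R\hot_RV_i$. Each factor of this ring is a valuation ring embedding in $\mO_{C_i}$ over $V_i$ (\S\ref{ss:site}). Decompose $Y'$ accordingly and use (B). After passing to a flat cover, $A\to Y'$ factors as $A\to A_{C_i}\to Y'$, with the second map over $V_i$. By construction $M\otimes\Bdrp(A_{C_i})=\Lambda_i$. Now (b) follows from \eqref{eq:indep}.
\end{proof}

\subsection{Descent}
The map $A^\square\to A$ need not be flat, so the next step requires an argument. It is vacuous for $X=\Spf\mO_K$.

\begin{proposition}\label{prop:modelsq}
The model $M$ is the pullback of a model $M^\square$ over $A^\square$.
\end{proposition}

\begin{proof}
The grading of $A$ induces a completed grading of $D_A=D_{A^\square}\otimes A\ang{I/p}$. By Proposition \ref{prop:unique}, the two pullbacks of $M$ to $A[\Theta]^\wedge$ coincide. Expanding coordinates in the basis $e_a$, we see that the homogeneous components $m_a$ of any $m\in\Gamma(M)\subset D_A[1/\xi]$ lie in $\Gamma(M)$, and that $m=\sum m_a$ with $(p,\xi)$-adic convergence of coordinates. The same holds for $M^\vee$.

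We claim that the degree zero part $\Gamma(M)_0$ spans the fiber of $M$ at every rank one point of $\mY$. Suppose first that $[p^\flat]\ne0$ there. Then no monomial in the $x_i^{1/p^k}$ vanishes. Multiplying $m_a$ by a monomial of degree $-a$ shows that $m_a$ lies in the span of $\Gamma(M)_0$. By continuity, so does $m$.

Suppose instead that $[p^\flat]=0$. Then the point lies in $\mY_{[1,\infty]}$ and $\xi\neq0$ there, so the fiber is spanned by $D_{A^\square}$. For $e\in D_{A^\square}$, write $\xi^he=\sum f_jm_j$ with $f_j\in A\ang{I/p}[1/p]$ and $m_j\in\Gamma(M)\cap D_A$. Approximate the $f_j$ by elements of $A[1/p]$ and project to degree zero. This exhibits $\xi^he$ as a limit in $D_A$ of elements of $\Gamma(M)_0[1/p]$, and proves the claim.

Every closed point of $U(A)$ is the support of a rank one point of $\mY$. So finitely many sections $m_j$ of degree zero generate $M$, and likewise finitely many $\lambda_k$ of degree zero generate $M^\vee$. The matrix $(\lambda_k(m_j))$ has entries in $A^\square$, and its image over $U(A)$ is the subbundle $M$. We may assume that $T$ has constant rank $e$. Then the minors of size $e+1$ vanish, and those of size $e$ generate an ideal of $A$ containing a power of $(p,\xi)$. Projecting to degree zero gives the same statements over $A^\square$. So the image of the matrix over $U(A^\square)$ is a subbundle $M^\square$, whose pullback is $M$.

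We have $M^\square[1/\xi]=\Gamma(M)_0[1/\xi]\subset D_{A^\square}[1/\xi]$, and Frobenius preserves degree zero. Hence $\varphi_M$ and the identification with $D_A[1/\xi]$ descend to $A^\square$. They remain isomorphisms because $A^\square\to A$ splits as a map of modules. Condition (a) holds because every point of $A^\square$ factors through $A$. In (b), at most one of $x_0,\dots,x_r$ is a nonunit in $Y'$. So $Y'\to Y'\hot_{A^\square}A$ is a flat cover, and (b) follows from the same condition for $M$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:point} and \ref{thm:family}]
By Propositions \ref{prop:adm} and \ref{prop:ff}, only essential surjectivity remains. By Proposition \ref{prop:cover}, the terms of the \v Cech nerve of $A^\square$ are flat over $R$ modulo $I$. Proposition \ref{prop:unique} therefore gives a descent datum on $M^\square$, and its uniqueness statement gives the cocycle condition. Let $\mE$ be the resulting analytic log prismatic $F$-crystal.

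Over the $v$-cover $\Spa\widetilde R[1/p]\to X_\eta$ we have $T(\mE)\cong T$ by Proposition \ref{prop:modelA}. This isomorphism respects descent data. Indeed, that can be checked at geometric points, where it follows from (a), because the descent datum is an isomorphism of models. Finally, $\varphi(\xi)$ is a unit in $A\ang{I/p}[1/p]$. Hence
\[
\varphi^*M\otimes A\ang{I/p}[1/p]=\varphi^*D_A\cong D_A,
\]
and so $\Xi(\mE)=\Xi$. This proves Theorem \ref{thm:family}. Theorem \ref{thm:point} is the case $X=\Spf\mO_K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tate}]
First, $C(j)^{\Gal_K}=0$ for all $j\ne0$. Otherwise a $j$-th root in $C(1)$ of a nonzero invariant would be fixed by an open subgroup, and Hilbert's Theorem 90 would give $C(1)^{\Gal_K}\ne0$.

Let $(T,\Xi)$ be semistable. By \eqref{eq:trivial}, $\xi^j\Xi/\xi^{j+1}\Xi$ is a direct sum of copies of $C(j)$. Hence $(\Xi[1/\xi]/\Xi)^{\Gal_K}=0$, and $T^{\Gal_K}\subset\Xi$. Applied to internal Homs, this shows that every equivariant map between the representations underlying two semistable pairs respects the lattices $\Xi$. The corollary now follows from Theorem \ref{thm:point}.
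\end{proof}

\end{document}
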